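\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\p}[1]{\mathbb{P}\left( #1 \right)}
\newcommand{\scal}[2]{\left\langle #1, #2 \right\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Isoperimetry in high-dimensional normed spaces and two problems of Busemann and Petty}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that every normed space of sufficiently high dimension satisfies the Euclidean isoperimetric inequality for its Hausdorff measures. In particular, in these dimensions the Euclidean sphere has the least area among all unit spheres, which answers a question of Busemann and Petty. The same estimates solve their fifth problem in all sufficiently high dimensions.
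\end{abstract}

\section{Introduction and results}

The unit circle of a normed plane, measured in its own norm, has length between $6$ and $8$, the extremes being the regular hexagon and the square. The Euclidean value $2\pi$ plays no role in this theorem of Go\l\k{a}b (see \cite{Th}). We shall see that high dimensions behave differently.

Let $K$ be an origin-symmetric convex body in $\R^n$. Let $\cH^k_K$ be the $k$-dimensional Hausdorff measure of the norm with unit ball $K$, and let $\kappa_k$ be the volume of the Euclidean unit ball in $\R^k$. We write $|x|$ for the Euclidean norm and $v(A) = \vol_n(A)/\kappa_n$, and we put
\begin{equation}\label{eq:N}
N_K(x) = \frac{\kappa_{n-1}|x|}{\vol_{n-1}(K \cap x^\perp)}, \quad x \neq 0, \qquad N_K(0) = 0.
\end{equation}
By the work of Busemann (see \cite{AT, Th}), for a convex body $A$ with surface area measure $S_A$,
\begin{equation}\label{eq:haus}
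\cH^n_K(A) = \frac{\vol_n(A)}{v(K)}, \qquad \cH^{n-1}_K(\partial A) = \int_{S^{n-1}} N_K \dd S_A.
\end{equation}

In their 1956 list of problems \cite{BP}, Busemann and Petty showed that the area $\cH^{n-1}_K(\partial K)$ of the unit sphere is at most $2n\kappa_{n-1}$, its value for the cube, and they asked for its minimum. Hensley's estimates from \cite{Hen} determine the minimum up to an absolute factor. As far as we know, its exact value has not been found in any dimension $n \geq 3$; we refer to \cite{AT, Th} for background. Our approach rests on the following classical fact.

\begin{theorem}[Busemann, \cite{Bus}]\label{thm:Bus}
For every origin-symmetric convex body $K$ in $\R^n$, the function $N_K$ is a norm.
\end{theorem}

Thus $N_K$ is the support function of an origin-symmetric convex body $J_K$, called the isoperimetrix. Up to scaling, it is the polar of the intersection body of $K$. Our main result is a sharp lower bound on its volume.

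\begin{theorem}\label{thm:main}
There is an absolute constant $n_0$ such that for every $n \geq n_0$ and every origin-symmetric convex body $K$ in $\R^n$,
\begin{equation}\label{eq:main}
v(K)^{n-1}\,v(J_K) \geq 1,
\end{equation}
with equality if and only if $K$ is an ellipsoid.
\end{theorem}

\begin{corollary}\label{cor:area}
Let $n \geq n_0$ and let $K$ be an origin-symmetric convex body in $\R^n$. Then every convex body $A$ in $\R^n$ satisfies
\[
\cH^{n-1}_K(\partial A) \geq n\kappa_n^{1/n}\,\cH^n_K(A)^{\frac{n-1}{n}}.
\]
In particular, $\cH^{n-1}_K(\partial K) \geq n\kappa_n$, with equality if and only if $K$ is an ellipsoid.
\end{corollary}

Some restriction on the dimension is necessary. Inequality \eqref{eq:main} fails for $2 \leq n \leq 5$, and the Euclidean sphere does not have the least area for $n = 2, 3$ (see Section \ref{sec:low}).

The fifth problem of \cite{BP} concerns the function
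\begin{equation}\label{eq:cone}
u \mapsto h_K(u)\vol_{n-1}(K \cap u^\perp), \qquad u \in S^{n-1},
\end{equation}
where $h_K$ is the support function of $K$. This is $n$ times the largest volume of a cone with base $K \cap u^\perp$ and apex in $K$. The problem asks whether, for $n \geq 3$, ellipsoids are the only bodies for which \eqref{eq:cone} is constant. Equivalently, is a normed space Euclidean if its balls solve its isoperimetric problem? In the plane every Radon curve has this property. Alfonseca, Nazarov, Ryabogin and Yaskin in \cite{ANRY} gave a positive answer for bodies sufficiently close to the Euclidean ball in the Banach--Mazur distance. In high dimensions we need no such assumption.

\begin{theorem}\label{thm:BP5}
There is an absolute constant $n_0$ such that for $n \geq n_0$, an origin-symmetric convex body in $\R^n$ for which \eqref{eq:cone} is constant is an ellipsoid.
\end{theorem}

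We have not computed $n_0$, and our arguments leave both problems open for $3 \leq n < n_0$.

Busemann's theorem is also used in the note of Kalarickal, Rotunno, Singh and Tkocz \cite{KRST}. They maximise $\|a\|_1/N_K(a)$, which for the cube is a multiple of \eqref{eq:cone}, without computing any section: the convexity of $N_K$ turns an average over the symmetries of a $1$-symmetric body into the required bound. We use convexity to extract geometric bounds from averages of $N_K$ (Lemma \ref{lm:J}). Our bodies need not have any symmetries besides the central one, and we average over the whole sphere. We first choose a position in which $1/N_K$ has no spherical harmonics of degree two, as is automatic for $1$-symmetric bodies. The new estimate is Lemma \ref{lm:key}. It shows that the Laplacian of $1/N_K$ is then controlled by an entropy, and the same entropy bounds the volume of $K$ from below.

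Removing the harmonics of degree two and using the decay of the eigenvalues of the Radon transform is the method of the local results \cite{FNRZ, ANRY}. Busemann's theorem was combined with concentration of measure by Anttila, Ball and Perissinaki in \cite{ABP}. The use of second derivatives in Lemma \ref{lm:key} is in the spirit of the second-order concentration of Bobkov, Chistyakov and G\"otze \cite{BCG}.

Section 2 contains the proofs. In Section 3 we discuss low dimensions and two further consequences of Theorem \ref{thm:main}.

\section{Proofs}

Throughout, $c, C, c_1, C_1$ are positive absolute constants, and $c, C$ may change from line to line. We write $a \asymp b$ for $cb \leq a \leq Cb$. The dimension $n$ exceeds a large absolute constant, and $m = n-1$. We denote by $\sigma$ the uniform probability measure on $S^{n-1}$ and, from now on, by $\|\cdot\|_p$ the norm of $L_p(\sigma)$. The symbols $\nabla$, $\nabla^2$, $\Delta$ stand for the spherical gradient, Hessian and Laplacian, and $\bar\nabla$ for the Euclidean gradient. For matrices and tensors, $|\cdot|$ is the Hilbert--Schmidt norm. The radial function of $K$ is $\rho_K$, so that $v(K) = \int \rho_K^n \dd\sigma$.

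\subsection{Preliminaries}

Besides standard facts about convex bodies and spherical harmonics (see \cite{Gro, Sch}), we use four known results. In the first three, $X$ is uniform on an origin-symmetric convex body $K$ in $\R^n$, and $s(u) = (\E\scal{X}{u}^2)^{1/2}$ for $u \in S^{n-1}$.

\begin{enumerate}[(A)]
\item The density $p_u$ of $\scal{X}{u}$ is even and log-concave, and
\[
12^{-1/2} \leq s(u)p_u(0) \leq 2^{-1/2}, \qquad (\E|\scal{X}{u}|^q)^{1/q} \leq Cq\,s(u), \quad q \geq 1
\]
(Hensley \cite{Hen} and Borell's lemma, see \cite{MP}).

\item If $X$ has identity covariance, then $\vol_n(K) \geq c^n$ (Klartag and Lehec \cite{KL}).

\item For every $F \in W^{1,2}(K)$, we have $\Var F(X) \leq C\log n \cdot \max_u s(u)^2 \cdot \E|\bar\nabla F(X)|^2$ (Klartag \cite{Kl}). This is needed only for Theorem \ref{thm:BP5}.

\item If $f$ is a probability density with respect to $\sigma$, then there are random vectors $\theta$, $\theta'$ with laws $\sigma$, $f\sigma$ whose geodesic distance satisfies $\E\, d(\theta,\theta')^2 \leq \frac{2}{n-2}\int f\log f \dd\sigma$ (Talagrand's inequality on the sphere, Otto and Villani \cite{OV}).
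\end{enumerate}

For $x \neq 0$, the density of $\scal{X}{x}$ at $0$ equals $\kappa_{n-1}/(\vol_n(K)N_K(x))$. Hence $N_{TK}(x) = |\det T|^{-1}N_K(T^\top x)$, that is,
\[
J_{TK} = |\det T|^{-1}\,TJ_K, \qquad T \in GL_n.
\]
So the left hand side of \eqref{eq:main} is linearly invariant, and it equals $1$ for ellipsoids. The hypothesis of Theorem \ref{thm:BP5} says that $K$ is a dilate of $J_K$, which is linearly invariant as well.

Let $R\phi(u)$ be the average of $\phi$ over $S^{n-1} \cap u^\perp$. On spherical harmonics of even degree $j$, the operators $-\Delta$ and $R$ have the eigenvalues
\[
\ell_j = j(j+n-2), \qquad \lambda_j = (-1)^{j/2}\frac{1\cdot 3 \cdots (j-1)}{(n-1)(n+1)\cdots(n+j-3)}.
\]
For $j \geq 4$ and $n \geq 15$,
\[
\left(\frac{\ell_{j+2}}{\ell_j}\right)^{3/2} \leq \left(1+\frac2j\right)^3 \leq 1 + \frac{10}{j} \leq 1 + \frac{n-2}{j+1} = \frac{|\lambda_j|}{|\lambda_{j+2}|}.
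\]
Consequently,
\begin{equation}\label{eq:mult}
\ell_j^{3/2}|\lambda_j| \leq \ell_4^{3/2}\lambda_4 \leq \frac{C}{\sqrt n}, \qquad j = 4, 6, \dots.
\end{equation}

\subsection{Choice of position}

To a body $K$ we attach the even functions $f$, $g$ on $S^{n-1}$ and the measure $\mu$ given by
\[
f = \rho_K^{m}, \qquad g = Rf = \frac{1}{N_K}, \qquad \mu = f\sigma.
\]

\begin{lemma}\label{lm:pos}
Every origin-symmetric convex body in $\R^n$ has a linear image $K$ for which $\mu$ is a probability measure and
\begin{enumerate}[(i)]
\item $\int \theta\otimes\theta \dd\mu(\theta) = \frac1n\Id$,
\item $c \leq g \leq C$,
\item $\int \scal{\theta}{y}^{20}\dd\mu(\theta) \leq Cn^{-10}$ and $\int (1-\scal{\theta}{y}^2)^{-20}\dd\mu(\theta) \leq C$, for every $y \in S^{n-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a linear image $K_0$ such that a vector $Z$ uniform on $K_0$ has identity covariance. By (B), for every $T \in SL_n$ the density of $TZ$ is at most $C^n$. Thus $\p{|TZ| \leq r\sqrt n} \leq (Cr)^n$ for $r > 0$, which gives
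\begin{equation}\label{eq:neg}
\left(\E|TZ|^{-100}\right)^{1/100} \leq \frac{C}{\sqrt n}.
\end{equation}
In particular, the variables $|TZ|^{-1}$ are uniformly integrable, so $T \mapsto \E|TZ|^{-1}$ is continuous on $SL_n$. This function tends to $0$ as $\|T\|_{op} \to \infty$. Indeed, $|TZ| \geq \|T\|_{op}|\scal{Z}{u}|$ for some unit vector $u = u(T)$, and $\scal{Z}{u}$ has density at most $1$ by (A), so $|TZ| \to \infty$ in probability.

Let $T$ be a maximiser and put $K = TK_0$, $X = TZ$. By Jensen's inequality and \eqref{eq:neg},
\[
n^{-1/2} \leq \E|Z|^{-1} \leq \E|X|^{-1} \leq Cn^{-1/2}.
\]
Differentiating $\E|e^{\tau M}X|^{-1}$ at $\tau = 0$, for symmetric traceless matrices $M$, we get
\begin{equation}\label{eq:crit}
\E\frac{\scal{X}{u}^2}{|X|^3} = \frac1n\,\E\frac{1}{|X|} \asymp n^{-3/2}, \qquad u \in S^{n-1}.
\end{equation}

We claim that $s(u) \asymp 1$. By the Cauchy--Schwarz inequality, (A) and \eqref{eq:neg}, the left hand side of \eqref{eq:crit} is at most $Cs(u)^2n^{-3/2}$. For the converse, the Paley--Zygmund inequality applied to $|X|^{-1}$ gives $\p{|X| \leq 2\sqrt n} \geq c_1$, whereas $\p{|\scal{X}{u}| \leq c_1s(u)/4} \leq c_1/2$ by (A). So the left hand side of \eqref{eq:crit} is at least $cs(u)^2n^{-3/2}$, and the claim follows. By (A),
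\begin{equation}\label{eq:sections}
\vol_{n-1}(K \cap u^\perp) \asymp \vol_n(K), \qquad u \in S^{n-1}.
\end{equation}

Fix $y \in S^{n-1}$ and let $X'$ be the orthogonal projection of $X$ onto $y^\perp$. The body $K$ contains a double cone of volume $\frac2n h_K(y)\vol_{n-1}(K \cap y^\perp)$, so $h_K(y) \leq Cn$ by \eqref{eq:sections}. The density of $X'$ is therefore at most $2h_K(y)/\vol_n(K) \leq C^n$, and \eqref{eq:neg} holds also with $X'$ in place of $TZ$. H\"older's inequality now yields
\begin{equation}\label{eq:moments}
\E\frac{\scal{X}{y}^{20}}{|X|^{21}} \leq Cn^{-21/2}, \qquad \E\left[\left(1 + \frac{\scal{X}{y}^2}{|X'|^2}\right)^{20}\frac{1}{|X|}\right] \leq Cn^{-1/2}.
\end{equation}

Finally, keeping $X$ as it is, dilate $K$ so that $\int f \dd\sigma = 1$. In polar coordinates,
\[
\int F \dd\mu = \frac{\E\left[F(X/|X|)\,|X|^{-1}\right]}{\E|X|^{-1}}
\]
for every nonnegative measurable $F$. Thus \eqref{eq:crit} gives (i) and \eqref{eq:moments} gives (iii). Since $\int g \dd\sigma = \int f \dd\sigma = 1$, \eqref{eq:sections} gives (ii).
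\end{proof}

For the rest of Section 2, $K$ is in this position. The bounds (iii) hold for $\sigma$ too, because under $\sigma$ the density of $\scal{\theta}{y}$ is proportional to $(1-t^2)^{(n-3)/2}$. By (i), the expansion of $f$ in spherical harmonics reads $f = 1 + f_4 + f_6 + \dots$. By \eqref{eq:mult}, $g$ then belongs to the Sobolev space $W^{2,2}(S^{n-1})$. We set
\[
D = \int f\log f \dd\sigma, \qquad \eta = \|f-1\|_1, \qquad \beta = \|\Delta g\|_2.
\]
Jensen's inequality gives
\begin{equation}\label{eq:gain}
v(K)^m = \left(\int f^{1/m}\dd\mu\right)^m \geq e^{D}.
\end{equation}

\subsection{An entropy bound for the section function}

\begin{lemma}\label{lm:key}
We have $\displaystyle \beta^2 \leq C\left(\frac1n + \sqrt\eta\right)\frac{D}{n}$.
\end{lemma}

\begin{proof}
We begin by writing $\Delta^2R^2$ as an integral operator. Given $y$, choose $u \perp y$ and then $\theta \perp u$ uniformly at random on the sphere. The law of $\theta$ is invariant under the rotations fixing $y$, and the density of $\scal{y}{\theta}$ is proportional to $(1-t^2)^{(n-4)/2}$. Therefore,
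\[
R^2\phi(y) = \gamma_n\int w(\scal{y}{\theta})\phi(\theta)\dd\sigma(\theta), \qquad w(t) = (1-t^2)^{-1/2},
\]
where $0 < \gamma_n \leq 1$ because $w \geq 1$. On functions of $t = \scal{y}{\theta}$, the Laplacian acts as $\mathcal{L} = (1-t^2)\partial_t^2 - (n-1)t\partial_t$, and
\[
\mathcal{L}w^a = a(n-2-a)w^a - a(n-3-a)w^{a+2}.
\]
So $k = \gamma_n\mathcal{L}^2w$ is a linear combination of $w$, $w^3$, $w^5$ with coefficients bounded by $Cn^2$. The operator $\mathcal{L}$ is symmetric for the weight $(1-t^2)^{(n-3)/2}$, and for large $n$ these powers of $w$ produce no boundary terms. By the Funk--Hecke formula, the operator with kernel $k(\scal{y}{\theta})$ thus has the eigenvalues $\ell_j^2\lambda_j^2$ on even harmonics. Put
\[
G(y) = \int k(\scal{y}{\theta})(f(\theta)-1)\dd\sigma(\theta), \qquad \text{so that} \qquad G = \sum_{j \geq 4}\ell_j^2\lambda_j^2f_j.
\]
Since $\beta^2 = \sum_{j \geq 4}\ell_j^2\lambda_j^2\|f_j\|_2^2$, we obtain, with the aid of \eqref{eq:mult},
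\begin{equation}\label{eq:G}
\int G \dd\sigma = 0, \qquad \int G \dd\mu = \beta^2, \qquad \|\nabla G\|_2^2 = \sum_{j \geq 4}\ell_j^5\lambda_j^4\|f_j\|_2^2 \leq \frac{C\beta^2}{n}.
\end{equation}

The function $f-1$ is orthogonal to all polynomials of degree at most two. In the definition of $G$ we may therefore replace $k$ by
\[
k_*(t) = k(t) - k(0) - \tfrac12k''(0)t^2.
\]
As $w$, $w^3$, $w^5$ are even and do not depend on $n$, we have for $|t| < 1$,
\begin{equation}\label{eq:kstar}
|k_*'(t)| \leq \frac{Cn^2|t|^3}{(1-t^2)^5}, \qquad |k_*''(t)| \leq \frac{Cn^2t^2}{(1-t^2)^5}, \qquad |k_*(t) - bt^4| \leq \frac{Cn^2t^6}{(1-t^2)^5},
\end{equation}
where $b = k^{(4)}(0)/24$ satisfies $|b| \leq Cn^2$. For large $n$ these bounds are square integrable on the sphere. Since $f$ is bounded, $G$ is of class $C^2$ and can be differentiated twice under the integral.

Let $y(\tau)$ be a great circle with unit speed and let $t = \scal{y(\tau)}{\theta}$. Then $\dot t = \scal{\dot y(\tau)}{\theta}$ and $\ddot t = -t$, so
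\[
\left|\frac{\mathrm{d}^2}{\mathrm{d}\tau^2}G(y(\tau))\right| \leq C\int \Psi\,|f-1| \dd\sigma, \qquad \Psi = \frac{n^2(t^2\dot t^2 + t^4)}{(1-t^2)^5}.
\]
H\"older's inequality and (iii), for both $\mu$ and $\sigma$, give $\int \Psi^2(f+1)\dd\sigma \leq C$. By the Cauchy--Schwarz inequality, the second derivative of $G$ along every great circle is thus at most $C\sqrt\eta$ in absolute value.

Now take $\theta$, $\theta'$ from (D). Taylor's formula along a shortest geodesic from $\theta$ to $\theta'$, together with \eqref{eq:G}, gives
\begin{align*}
\beta^2 = \E\left[G(\theta') - G(\theta)\right] &\leq \E\left[|\nabla G(\theta)|\,d(\theta,\theta')\right] + C\sqrt\eta\;\E\, d(\theta,\theta')^2 \\
&\leq \frac{C\beta}{\sqrt n}\sqrt{\frac Dn} + C\sqrt\eta\,\frac Dn.
\end{align*}
The first term on the right is at most $\beta^2/2 + CD/n^2$, and the lemma follows.
\end{proof}

\subsection{The size of the isoperimetrix}

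This is where Busemann's theorem enters. For an arbitrary positive function $N$ on the sphere, closeness to $1$ in $W^{2,2}$ would not bound the volume of $\bigcap_u\{x : \scal{x}{u} \leq N(u)\}$ as in the next lemma, since $N$ may be lowered near a fine net at almost no cost in that norm. Convexity rules this out.

\begin{lemma}\label{lm:J}
Let $J = J_K$. For every $0 < p \leq n$,
\[
\max\left\{e^{-C\sqrt n\beta},\ 1 - C\beta^2\right\} \leq \int \rho_J^p \dd\sigma \leq e^{C\beta^2}.
\]
\end{lemma}

\begin{proof}
Write $N = N_K = 1/g$. We use (ii) freely. Since $\int g \dd\sigma = 1$, the spectral gap of the sphere and Bochner's formula give
\begin{equation}\label{eq:sob}
\|g-1\|_2 \leq \frac{\beta}{m}, \qquad \|\nabla g\|_2 \leq \frac{\beta}{\sqrt m}, \qquad \|\nabla^2 g\|_2 \leq \beta.
\end{equation}

\emph{The upper bound.} By the inequalities of H\"older and Urysohn,
\[
\|\rho_J\|_p \leq v(J)^{1/n} \leq \int N \dd\sigma = 1 + \int\frac{(g-1)^2}{g}\dd\sigma \leq 1 + \frac{C\beta^2}{n^2}.
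\]

\emph{The first lower bound.} Let $x \in S^{n-1}$ be a point of differentiability of $N$. By Theorem \ref{thm:Bus}, $N$ lies above its tangent linear form at $x$, so for every unit vector $u$,
\[
N(u) \geq \scal{N(x)x + \nabla N(x)}{u} \geq N(x)\scal{x}{u} - |\nabla N(x)|.
\]
Dividing by $N(x)N(u)$, we get
\[
\frac{1}{\rho_J(x)} = \max_{u \in S^{n-1}}\frac{\scal{x}{u}}{N(u)} \leq g(x) + C|\nabla g(x)|.
\]
Jensen's inequality and \eqref{eq:sob} yield
\[
\int\rho_J^p \dd\sigma \geq \left(\int\rho_J^{-1}\dd\sigma\right)^{-p} \geq \left(1 + \frac{C\beta}{\sqrt n}\right)^{-p} \geq e^{-C\sqrt n\beta}.
\]

\emph{The second lower bound.} The function $g$ is Lipschitz, bounded below and in $W^{2,2}$, so $N$ is in $W^{2,2}$. Define almost everywhere
\[
\Phi = N^p\left(1 + \frac{|\nabla N|^2}{N^2}\right)^{\frac{p-n}{2}}\det\left(\Id + \frac{\nabla^2N}{N}\right).
\]
We claim that
\begin{equation}\label{eq:Phi}
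\Phi \geq 0 \quad \text{a.e.} \qquad \text{and} \qquad \int\rho_J^p \dd\sigma \geq \int\Phi \dd\sigma.
\end{equation}
Suppose first that $N$ is the support function of a smooth body with positive curvature. The boundary point with normal $u$ is $x(u) = N(u)u + \nabla N(u)$, and the map $u \mapsto x(u)/|x(u)|$ has the Jacobian $N|x|^{-n}\det(\nabla^2N + N\,\Id)$. This gives \eqref{eq:Phi}, with equality of the integrals. In general, average $N$ over rotations against a smooth approximate identity and add a constant decreasing to $0$. By Theorem \ref{thm:Bus}, this produces support functions of smooth bodies with positive curvature. They converge to $N$ uniformly and in $W^{2,2}$, so \eqref{eq:Phi} follows from Fatou's lemma along a subsequence.

Put $A = -\nabla^2g/g$ and $Y = -p\log g + \tr A$. As symmetric matrices,
\[
\frac{\nabla^2N}{N} = A + \frac{2\,\nabla g\otimes\nabla g}{g^2} \geq A.
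\]
We now check that almost everywhere
\begin{equation}\label{eq:pointwise}
\Phi \geq 1 + Y - Y^2 - 5|A|^2 - n\frac{|\nabla g|^2}{g^2}.
\end{equation}
If $|A| \leq \frac12$, then $\log\det(\Id + A) \geq \tr A - |A|^2$. Hence $\log\Phi \geq Y - |A|^2 - n|\nabla g|^2/g^2$, and we use $\Phi \geq 1 + \log\Phi$. If $|A| > \frac12$, then the right hand side of \eqref{eq:pointwise} is negative, because $1 + Y - Y^2 \leq \frac54$, whereas $\Phi \geq 0$.

It remains to integrate \eqref{eq:pointwise}. We have $\int\log g \dd\sigma \leq 0$ by Jensen's inequality, so by \eqref{eq:sob},
\begin{gather*}
\int Y \dd\sigma \geq -\int\frac{\Delta g}{g}\dd\sigma = -\int\frac{|\nabla g|^2}{g^2}\dd\sigma \geq -C\beta^2, \\
\int Y^2 \dd\sigma \leq C\left(n^2\|g-1\|_2^2 + \beta^2\right) \leq C\beta^2.
\end{gather*}
The last two terms of \eqref{eq:pointwise} also have integrals at least $-C\beta^2$, by \eqref{eq:sob}.
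\end{proof}

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:area}}

Since $\eta \leq 2$, Lemma \ref{lm:key} gives $\beta^2 \leq CD/n$. Lemma \ref{lm:J} with $p = n$ then gives
\[
v(J_K) \geq e^{-C_1\sqrt D} \qquad \text{and} \qquad v(J_K) \geq 1 - \frac{C_1D}{n}.
\]
If $D \geq 4C_1^2$, the first bound shows that $v(J_K) \geq e^{-D/2}$. If $D \leq 4C_1^2$ and $n \geq \max\{8C_1^3, 4C_1\}$, then $C_1D/n \leq \frac12$, and the second bound shows that $v(J_K) \geq e^{-2C_1D/n} \geq e^{-D/2}$. In both cases, by \eqref{eq:gain},
\[
v(K)^{n-1}v(J_K) \geq e^{D/2} \geq 1.
\]
Equality in \eqref{eq:main} forces $D = 0$. Then $f = 1$, so $K$ is a ball. This proves Theorem \ref{thm:main}.

For the corollary, \eqref{eq:haus} and Minkowski's first inequality give
\begin{align*}
\cH^{n-1}_K(\partial A) = \int h_{J_K}\dd S_A &\geq n\vol_n(A)^{\frac{n-1}{n}}\vol_n(J_K)^{\frac1n} \\
&= n\kappa_n^{1/n}\,\cH^n_K(A)^{\frac{n-1}{n}}\left(v(K)^{n-1}v(J_K)\right)^{\frac1n},
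\end{align*}
and we apply Theorem \ref{thm:main}. For $A = K$ we have $\cH^n_K(K) = \kappa_n$. Equality then requires equality in \eqref{eq:main}, and it does hold for ellipsoids.\hfill$\square$

\subsection{Proof of Theorem \ref{thm:BP5}}

Suppose that $K = aJ$, where $J = J_K$ and $a > 0$. Then $h_K = a/g \asymp a$, hence $\rho_K \asymp a$. Since $\int\rho_K^m \dd\sigma = 1$, we conclude that $\rho_K \asymp 1$. We first need to know that $\beta$ is small.

\medskip
\textbf{Claim.} $\beta^2 \leq C(\log n)^2/n$.
\medskip

Granting the claim, Lemma \ref{lm:J} gives, for large $n$,
\[
\left|\log\int\rho_J^p \dd\sigma\right| \leq C\beta^2, \qquad 0 < p \leq n.
\]
Moreover, $f = \rho_J^m/\int\rho_J^m \dd\sigma$. Using $p = m/2$ and $p = m$, we get $\int\sqrt f \dd\sigma \geq 1 - C\beta^2$, so
\[
\eta \leq \|\sqrt f - 1\|_2\,\|\sqrt f + 1\|_2 \leq C\beta.
\]
Using $p = n$ and $p = m$, we get $v(K) = \int f^{n/m}\dd\sigma \leq e^{C\beta^2}$, so $D \leq Cn\beta^2$ by \eqref{eq:gain}. Lemma \ref{lm:key} now reads
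\[
\beta^2 \leq C\left(\frac1n + \sqrt\beta\right)\beta^2.
\]
By the claim, the factor in front of $\beta^2$ on the right is less than $1$ for large $n$. Thus $\beta = 0$, so $g$ is constant and $K = aJ$ is a ball.\hfill$\square$

\begin{proof}[Proof of the claim]
Let $X$ be uniform on $K$ and let $\Theta = X/|X|$. The law of $\Theta$ is proportional to $\rho_K\mu$, so it is comparable to $\mu$ up to absolute factors. Given $\Theta$, the ratio $|X|/\rho_K(\Theta)$ has the density $nr^{n-1}$ on $[0,1]$. Hence $\E[|X|^{-2} \mid \Theta] \leq C$, and $\E\scal{X}{u}^2 \leq C/n$ for unit vectors $u$, by (i). For a smooth function $F$ on $\R^n$, we apply (C) to $x \mapsto F(x/|x|)$ and obtain
\begin{equation}\label{eq:poinc}
\Var_\mu F \leq P\int|\bar\nabla F|^2 \dd\mu, \qquad P = \frac{C\log n}{n}.
\end{equation}

Consider the symmetric tensor $Q = \int\theta^{\otimes 4}(f(\theta)-1)\dd\sigma(\theta)$, and write $Q\theta^j$ for its contraction with $j$ copies of $\theta$. By (i), $Q$ is traceless. It is therefore orthogonal to $\int\theta^{\otimes 4}\dd\sigma$, which is a combination of products of Kronecker deltas, and so $|Q|^2 = \int Q\theta^4 \dd\mu$. Under $\mu$, the entries of $Q\theta^3$ have mean zero because they are odd, and those of $Q\theta^2$ have mean zero by (i). Applying \eqref{eq:poinc} twice, entry by entry, and then (i), we get
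\[
|Q|^4 \leq \int|Q\theta^3|^2 \dd\mu \leq 9P\int|Q\theta^2|^2 \dd\mu \leq 36P^2\int|Q\theta|^2 \dd\mu = \frac{36P^2}{n}|Q|^2.
\]
Thus $|Q|^2 \leq C(\log n)^2/n^3$. Finally, by \eqref{eq:G},
\[
\beta^2 = \iint k_*(\scal{y}{\theta})(f(y)-1)(f(\theta)-1)\dd\sigma(y)\dd\sigma(\theta).
\]
The term $bt^4$ of $k_*$ contributes $b|Q|^2 \leq C(\log n)^2/n$. By \eqref{eq:kstar}, H\"older's inequality and (iii) for $\mu$ and $\sigma$, the remainder contributes at most $Cn^2 \cdot n^{-3}$.
\end{proof}

\section{Concluding remarks}

\subsection{Low dimensions}\label{sec:low}

In the plane, $J_K$ is a rotation of the polar body $K^\circ$, so \eqref{eq:main} is reversed by the Blaschke--Santal\'o inequality. For $n \geq 3$, let $H$ be a spherical harmonic of even degree $j \geq 2$ with $\|H\|_2 = 1$, and define $K$ by $\rho_K^m = 1 + \e H$. This body is convex for small $\e$, and $N_K = (1 + \e\lambda_jH)^{-1}$. If a body has support function $1 + z$ with $z$ small in $C^2$, then up to second order its normalised volume is $1 + n\int z \dd\sigma + \frac n2\int(mz^2 - |\nabla z|^2)\dd\sigma$. It follows that
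\[
v(K)^{n-1}v(J_K) = 1 + \frac n2\left(\frac1m - \lambda_j^2(\ell_j - n - 1)\right)\e^2 + O(\e^3).
\]
For $j = 4$ the bracket has the sign of $(n-1)(n+1)^2 - 9(3n+7)$, which is negative for $n = 3, 4, 5$. So \eqref{eq:main} fails in these dimensions. We do not know whether it holds for all $n \geq 6$.

For the same body, the measure $S_K/(n\kappa_n)$ has the density $1 + \e(1 - \ell_j/m)H + O(\e^2)$ with respect to $\sigma$. Its total mass is $\int\rho_K^m(1 + |\nabla\log\rho_K|^2)^{1/2}\dd\sigma$. Hence
\[
\frac{\cH^{n-1}_K(\partial K)}{n\kappa_n} = 1 + \left(\frac{\ell_j}{2m^2} + \lambda_j^2 + \lambda_j\frac{\ell_j - m}{m}\right)\e^2 + O(\e^3).
\]
For $n = 3$ and $j = 6$, we have $\ell_6 = 42$ and $\lambda_6 = -\frac{5}{16}$, and the bracket equals $-\frac{231}{256}$. Thus some three-dimensional unit spheres have area less than $4\pi$.

\subsection{Busemann's intersection inequality}

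The body $J_K^\circ$ has radial function $\vol_{n-1}(K \cap u^\perp)/\kappa_{n-1}$, and the classical intersection inequality of Busemann (see \cite{Sch}) reads $v(J_K^\circ) \leq v(K)^{n-1}$. The Blaschke--Santal\'o inequality and \eqref{eq:main} give
\[
v(J_K^\circ) \leq \frac{1}{v(J_K)} \leq v(K)^{n-1}.
\]
So Theorem \ref{thm:main} strengthens that inequality for origin-symmetric convex bodies in high dimensions.

\subsection{Inscribed cones}

Theorem \ref{thm:main} also shows that, among bodies of a given volume, ellipsoids maximise the minimum of \eqref{eq:cone}.

\begin{corollary}
Let $n \geq n_0$ and let $K$ be an origin-symmetric convex body in $\R^n$. Then
\[
\min_{u \in S^{n-1}} h_K(u)\vol_{n-1}(K \cap u^\perp) \leq \frac{\kappa_{n-1}}{\kappa_n}\vol_n(K),
\]
with equality if and only if $K$ is an ellipsoid.
\end{corollary}

\begin{proof}
Write the minimum as $a\kappa_{n-1}$. Then $h_K \geq aN_K$, that is $K \supset aJ_K$. Hence $v(K)^n \geq a^nv(K)^{n-1}v(J_K) \geq a^n$. Equality forces equality in \eqref{eq:main}, and it holds for ellipsoids.
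\end{proof}

\end{document}
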